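\documentclass[12pt, oneside]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{emp}[thm]{\kern -4pt}

\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\Qb}{{\overline{\mathbb Q}}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\pr}{\operatorname{pr}}

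\begin{document}

\title[Curves of every genus with many points]
{Curves of every genus with many points over a fixed number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field, and let $B(g,K)$ be the supremum of $|X(K)|$ over
all curves $X/K$ of genus $g\ge 2$. Constructions of Mestre and Brumer show
that $B(g,\bQ)\ge 8g+12$. We show that the slope $8$ can be replaced by any
constant, over a field which does not depend on the genus.

\medskip
\noindent{\bf Theorem.} {\it For every $C>0$ there is a number field $K$ such
that $B(g,K)\ge Cg$ for all $g\ge2$.}
\medskip

We first use the Golod--Shafarevich inequality to build an \'etale tower of
arithmetic surfaces in which many points split completely. The genera in such a
tower are very sparse. We reach all the other genera by means of double covers,
which we find with the arithmetic Riemann--Roch theorem and an inequality of
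Delsarte from coding theory. A refinement gives at least $C^g$ such curves in
each large genus $g$.
\end{abstract}

\maketitle

Let $K$ be a number field. By a curve over $K$ we mean a smooth, projective,
geometrically connected curve. For $g\ge2$, set
$$
B(g,K):=\sup\{\,|X(K)| \ : \ X/K \mbox{ a curve of genus } g\,\}.
$$
Caporaso, Harris, and Mazur \cite{CHM1} deduced the finiteness of $B(g,K)$ from
the weak Lang conjecture. In \cite{CHM2} they take up the problem of how such
bounds grow with $g$, and they record the constructions of Mestre and Brumer.
These give $B(g,\bQ)\ge 8g+12$, and also infinite families of curves with
$16(g+1)$ points over fields whose degrees grow with $g$.

For a single genus, one obtains as many points as one likes by enlarging the
field. We are concerned here with what one field can do for all genera at once.
Is there an absolute constant $C$ such that every number field $K$ has
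$B(g,K)\le Cg$ for all large $g$, or at least for infinitely many $g$? We know
of no earlier construction in which the slope can be made arbitrarily large
while the field stays fixed.

Two results are closely related to this question. The first concerns finite
fields, where Serre \cite{Ser} had obtained curves with many points for a sparse
set of genera and had asked about the remaining ones.

\medskip
\noindent{\bf Theorem} (Elkies--Howe--Kresch--Poonen--Wetherell--Zieve,
\cite{E+}). {\it There is an absolute constant $d>0$ such that, for every prime
power $q$ and every $g$, some curve of genus $g$ over $\bF_q$ has at least
$d(\log q)g$ rational points.}
\medskip

The second provides an analogue in characteristic zero of the class field towers
used by Serre.

\medskip
\noindent{\bf Theorem} (Keller--Pagano, \cite{K-P}; Chenal, \cite{Che}).
{\it There is a regular projective arithmetic surface over $\bZ$ with a section,
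having geometrically connected finite \'etale covers of unbounded degree in
which this section splits completely.}
\medskip

The generic fibers of these covers have a number of rational points proportional
to their genus. The constant of proportionality obtained in this way is very
small, and the genus roughly doubles at each step. We shall prove:

\medskip
\noindent{\bf Theorem \ref{thm.main}} {\it For every $C>0$ there is a number
field $K$ such that $B(g,K)\ge Cg$ for all $g\ge 2$.}
\medskip

Both forms of the question above thus have a negative answer. Our field $K$
depends on $C$, and we do not decide whether $B(g,K)/g$ is bounded for any given
$K$.

The first step of the proof is a tower in which the number of split points is a
large multiple of the genus. For this we follow Chenal \cite{Che}. The use of a
hyperelliptic curve with rational Weierstrass points and few bad primes comes
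from \cite{Che} and \cite{K-P}, and the combination of specialization at $2$
with Vinberg's inequality comes from \cite{Che}. We impose the additional
splitting conditions by relations of large depth, as Hajir, Maire, and
Ramakrishna \cite{HMR} do for towers of number fields.

The main difficulty is to fill the gaps between the genera of the tower. As in
\cite{E+}, we use double covers $z^2=f$ of the curves in the tower. Over a
finite field there are only two square classes, so that a quadratic twist of any
double cover has many points. Over a number field, the values of a function $f$
at $N$ points will in general lie in $N$ different square classes. Forcing them
to be squares by interpolation costs a number of branch points proportional to
$N$, and this destroys the slope. We show instead that the curves of the tower
carry very many functions whose values at all the split points lie in one finite
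set, the same at every level. The square roots of these values can be adjoined
once and for all. The existence of these functions follows from the arithmetic
Riemann--Roch theorem, and it is for this purpose that the tower must be \'etale
on integral models. Their tuples of values form a code of high rate. Delsarte's
inequality then shows that they have enough different numbers of zeros to allow
us to prescribe the genus exactly.

The tower is built in the first section. The second section contains the
construction of the functions and of the double covers, and ends with the proof
of the main theorem. In the third, we count the curves obtained and give an
application to fields of slowly growing degree.

\section{The method of Golod--Shafarevich}\label{sec.tower}

The following notation will be in force throughout the paper. Let $h$ be a large
integer, and let $2^N$ be the least power of $2$ with $2^N\ge 8(h+1)$. Let
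$X/\bQ$ be the hyperelliptic curve of genus $h$ given by
$$
y^2=\prod_{a=1}^{h+1}(x-a)(x-a-2^N).
$$
The roots on the right are distinct integers between $1$ and $17(h+1)$. The two
points at infinity are rational, and we denote one of them by $\infty$. Set
$b:=\lfloor (h\log h)/20\rfloor$, and let
$$
S:=\{p \mbox{ prime} \ : \ p\le b\},\qquad
T:=\{t\in\bZ \ : \ 17(h+1)<t\le b\}.
$$
Put $r:=|S|+1$. By the prime number theorem, $r\sim h/20$. We take $h$ so large
that
\begin{equation}\label{eq.large}
h\ge 16r \qquad\mbox{and}\qquad |T|>22h,
\end{equation}
and we note that $|T|/h\to\infty$ with $h$.

Let $\bQ_S$ be the maximal pro-$2$ extension of $\bQ$ unramified outside $S$ and
the real place, and let $G_S$ be its Galois group. The quadratic subfields of
$\bQ_S$ correspond to the square classes generated by $-1$ and $S$. Hence $G_S$
is generated by $r$ elements. (Generators of profinite groups are always meant
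topologically.) An {\it arithmetic surface} is an integral scheme of dimension
$2$, flat and projective over $\bZ$. Our goal in this section is the following
statement.

\begin{thm}\label{thm.tower}
There are a finite Galois extension $L/\bQ$ contained in $\bQ_S$, regular
arithmetic surfaces $\cY_i$, and morphisms
$$\cdots\longrightarrow\cY_2\longrightarrow\cY_1\longrightarrow\cY_0
\longrightarrow\bP^1_{\bZ}$$
with the following properties.
\begin{enumerate}[\rm a)]
\item Each morphism $\cY_{i+1}\to\cY_i$ is finite \'etale of degree $2$.
\item The generic fiber $Y_i$ of $\cY_i$ is geometrically connected. The map
$Y_i\to\bP^1_{\bQ}$ is a finite \'etale cover $Y_i\to X$ followed by $x$.
\item For all $i$, every point of $Y_i(\Qb)$ above $T$ is rational over $L$.
\end{enumerate}
\end{thm}

\begin{emp}\label{emp.GS}
Let $F$ be a free pro-$2$ group of finite rank $d$, and let $F_n$ denote its
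Zassenhaus filtration. The group $F_2$ is the Frattini subgroup of $F$, and
$F_n$ contains all commutators of length $n$ and all $2^n$-th powers. We need
the Golod--Shafarevich theorem in Vinberg's form (\cite{Vin}; see also
\cite{Ers}). Let $\rho_1,\dots,\rho_s$ be elements of $F$ with
$\rho_j\in F_{n_j}$ and $n_j\ge2$. If
$$1-d\tau+\sum_{j=1}^s\tau^{n_j}<0$$
for some $\tau\in(0,1)$, then the quotient of $F$ by the closed normal subgroup
generated by the $\rho_j$ is infinite.
\end{emp}

\begin{lemma}\label{lem.cut}
Let $F$ be a free pro-$2$ group of finite rank $d\ge h$. Let $Q$ be the quotient
of $F$ by at most $2hr$ relations lying in $F_2$. Let $A_1,\dots,A_s$ be closed
subgroups of $Q$, each generated by at most $2r$ elements. Then $Q$ has an
infinite pro-$2$ quotient in which every $A_j$ has finite image.
\end{lemma}

\noindent{\bf Proof:} Let $n\ge2$. For each $j$, lift $2r$ generators of $A_j$
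to $F$. Impose as further relations the $2^n$-th powers of these lifts, and their
$(2r)^n$ left-normed commutators of length $n$. In the resulting quotient, the
image of $A_j$ is nilpotent and generated by finitely many elements of finite
order. It is therefore finite.

With $\tau:=2/h$, the expression in \ref{emp.GS} is at most
$$
1-2+\frac{8r}{h}+2s\left(\frac{4r}{h}\right)^n\le-\frac12+\frac{2s}{4^n},
$$
by \eqref{eq.large}. This is negative when $n$ is large. \qed

\begin{emp}\label{emp.sp}
The normalization of $\bP^1_{\bZ}$ in the function field of $X$ is smooth over
the primes outside $S$. By resolving its singularities and blowing up further
above $S$, we obtain a regular arithmetic surface $\cX\to\bP^1_{\bZ}$ with
generic fiber $X$, smooth outside $S$, whose reduced fibers have strict normal
crossings (\cite{Liu}, sections 8.3 and 9.2).

We base fundamental groups at $\infty$. This point defines a splitting $s$, with
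$$\pi_1(X)=\pi_1(X_{\Qb})\rtimes s(G_{\bQ}).$$
Let $\Delta$ be the maximal pro-$2$ quotient of $\pi_1(X_{\Qb})$. It is
generated by $2h$ elements $\xi_1,\dots,\xi_{2h}$.

For a prime $p$, let $\cO_p\subset\Qb$ be a strict henselization of $\bZ$ at
$p$, with field of fractions $K_p$. Thus $I_p:={\rm Gal}(\Qb/K_p)$ is an inertia
group at $p$. Since $\cX_{\cO_p}$ is normal, the homomorphism
\begin{equation}\label{eq.sp}
\pi_1(X_{K_p})=\pi_1(X_{\Qb})\rtimes s(I_p)\longrightarrow\pi_1(\cX_{\cO_p})
\end{equation}
is surjective. It is trivial on $s(I_p)$, because $\infty$ extends to a section
over $\cO_p$. Let $\Phi_p$ be the maximal pro-$2$ quotient of
$\pi_1(\cX_{\cO_p})$. We obtain a surjection
$$\spe_p:\Delta\longrightarrow\Phi_p$$
which is invariant under $I_p$. When $p\notin S$, it is an isomorphism by
Grothendieck's specialization theorem (\cite{SGA1}, X.3.9).
\end{emp}

\begin{lemma}\label{lem.two}
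The group $\Phi_2$ is a free pro-$2$ group, of finite rank at least $h$.
\end{lemma}

\noindent{\bf Proof:} The group $H^2(\Phi_2,\bF_2)$ injects into the \'etale
cohomology group $H^2(\cX_{\cO_2},\bF_2)$. By proper base change, the latter is
the second cohomology group of the special fiber. This fiber is a proper curve
over $\overline{\bF}_2$, so the Artin--Schreier sequence shows that the group
vanishes. Hence $\Phi_2$ is free. Its rank is the dimension of
$H^1(\cX_{\cO_2},\bF_2)$, and is finite because $\spe_2$ is surjective.

For $1\le a\le h+1$, set
$$
f_a:=\frac{x-a-2^N}{x-a}=1-\frac{2^N}{x-a}.
$$
The square root of $f_a$ defines an \'etale double cover of $X$. The product of
all the $f_a$ is a square in $\bQ(X)$. By the usual description of the
$2$-torsion of a hyperelliptic jacobian, this is the only relation among these
covers over $\Qb$. It thus suffices to show that they extend to \'etale covers
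of $\cX_{\cO_2}$.

Let $w$ be the valuation attached to a component of the special fiber,
normalized by $w(2)=1$. If $w(x-a)<N-2$, then $w(f_a-1)>2$, and $f_a$ is a
square in the completion at $w$. For $a\ne a'$ we have $|a-a'|<2^{N-3}$, so that
$w(a-a')<N-3$. The inequality $w(x-a)<N-2$ therefore fails for at most one $a$.
As the product of the $f_a$ is a square, all of them are squares in the
completion. The covers are thus unramified in codimension $1$, and they are
\'etale by purity of the branch locus. \qed

\begin{emp}{\bf Proof of \ref{thm.tower}:}
The Weierstrass points of $X$ are rational, so $G_{\bQ}$ acts trivially on the
Frattini quotient of $\Delta$. It follows that $G_{\bQ}$ acts on $\Delta$
through a pro-$2$ group (\cite{DDMS}, 5.5). By \ref{emp.sp}, this action is
unramified outside $S$, and so it factors through $G_S$. Let
$\sigma_1,\dots,\sigma_r$ generate $G_S$. Let $Q$ be the quotient of $\Phi_2$ by
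the $2hr$ relations
$$
\spe_2\big(\sigma_j(\xi_l)\,\xi_l^{-1}\big),\qquad 1\le j\le r,\quad 1\le l\le 2h.
$$
These relations lie in the Frattini subgroup. Let $\pr:\Delta\to Q$ be the
projection. The homomorphisms $\pr\circ\,\sigma_j$ and $\pr$ agree on the
$\xi_l$. Hence $\pr\circ\,\sigma=\pr$ for every $\sigma\in G_{\bQ}$, and the
formula
$$\psi(\gamma\, s(\sigma)):=\pr(\gamma),\qquad\gamma\in\pi_1(X_{\Qb}),$$
defines a continuous homomorphism $\psi:\pi_1(X)\to Q$. Its restriction to
$\pi_1(X_{\Qb})$ is surjective.

We now examine the ramification of $\psi$ on $\cX$. Suppose that $p=2$ or
$p\notin S$. Then $\pr$ factors through $\spe_p$, so that $\psi$ kills the
kernel of \eqref{eq.sp}. The covers defined by $\psi$ are therefore \'etale
above $p$.

Suppose next that $p\in S$ is odd. The covers are then tame along the fiber at
$p$. By Abhyankar's lemma (\cite{SGA1}, XIII.5.3), the inertia group in $Q$ of a
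component of this fiber is procyclic. The inertia group of a point lying on a
single component is conjugate to that of the component, and the inertia group of
a crossing point is generated by two elements. Thus the inertia groups of all
the points of $\cX$ fall into finitely many conjugacy classes, and each of them
is generated by two elements.

Let $P$ be a closed point of $X$ above $t\in T$. Its residue field $\bQ(P)$ is
generated by the square root of an integer whose prime factors are in $S$. So
$\bQ(P)\subset\bQ_S$. The point $P$ extends to a point of $\cX$ over the ring of
integers of $\bQ(P)$. The homomorphism $\psi_P:G_{\bQ(P)}\to Q$ induced by
$\psi$ is therefore unramified at the finite places outside $S$, and it factors
through ${\rm Gal}(\bQ_S/\bQ(P))$. This group has index at most $2$ in $G_S$. By
Schreier's formula, the image of $\psi_P$ is generated by at most $2r$ elements.

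We apply \ref{lem.cut}, as we may by \ref{lem.two}, to representatives of the
classes of inertia groups and to the images of the finitely many $\psi_P$. We
obtain an infinite quotient $\Gamma$ of $Q$ in which all these subgroups become
finite. Choose an open normal subgroup $\Gamma_0$ of $\Gamma$ meeting every
inertia group trivially. Choose then open normal subgroups
$\Gamma_0\supset\Gamma_1\supset\cdots$ of $\Gamma$, each of index $2$ in the one
before. Let $Y_i\to X$ be the \'etale cover with group $\Gamma/\Gamma_i$. It is
geometrically connected, which gives b). The homomorphisms
$G_{\bQ(P)}\to\Gamma$ have finite images, so that they all become trivial over
some finite Galois extension $L\subset\bQ_S$ containing the fields $\bQ(P)$.
This gives c).

Finally, let $\cN_i$ be the normalization of $\cX$ in the function field of
$Y_i$. The group $\Gamma_0/\Gamma_i$ acts on $\cN_i$ with trivial inertia groups
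and with quotient $\cN_0$. Hence $\cN_i\to\cN_0$ is finite \'etale. Let
$\cY_0\to\cN_0$ be a desingularization, and set
$\cY_i:=\cY_0\times_{\cN_0}\cN_i$. These surfaces are regular and satisfy a).
\qed
\end{emp}

\section{Constructing curves of every genus}\label{sec.genus}

Fix a tower as in \ref{thm.tower}. We write $x$ for each of the morphisms
$\cY_i\to\bP^1_{\bZ}$. Let $\delta_i=2^i\delta_0$ be the degree of $x$ on $Y_i$.
The genus $g_i$ of $Y_i$ satisfies
\begin{equation}\label{eq.genus}
2g_i-2=(h-1)\delta_i.
\end{equation}
Let $\cP_i\subset Y_i(L)$ be the set of the $|T|\delta_i$ points above $T$. In
what follows, constants may depend on the tower, but never on $i$.

\begin{emp}{\bf Functions with small values.}
\end{emp}

Let $k$ be an integer with $h<k\le|T|$. Let $\cL$ denote the line bundle
$x^*\cO(k-1)$, on any of the surfaces $\cY_i$, and set
$$\Lambda_i(k):=H^0(\cY_i,\cL).$$
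The degree of $\cL$ on $Y_i$ is $(k-1)\delta_i>2g_i-2$. So $\Lambda_i(k)$ is a
free abelian group of rank
\begin{equation}\label{eq.rank}
m_i(k):=\left(k-1-\frac{h-1}{2}\right)\delta_i,
\end{equation}
and $H^1(\cY_i,\cL)$ is finite. We regard the elements of
$\Lambda_i(k)\otimes\cO_L$ as regular functions on the preimage of
${\mathbb A}^1_{\cO_L}$. Their values at the points of $\cP_i$ lie in $\cO_L$.

Choose a Hermitian metric on $Y_0(\bC)$, and a Hermitian metric on $\cL$ for
which $\cL\otimes\omega_{Y_0}^{-1}$ has positive curvature. We take both to be
invariant under complex conjugation, and we pull them back to each $Y_i(\bC)$.
The $L^2$-norm then makes $\Lambda_i(k)$ a Euclidean lattice.

\begin{prop}\label{pro.covol}
There is a constant $c_1$ such that $\log\covol\Lambda_i(k)\le c_1\delta_i$ for
all $i$.
\end{prop}

\noindent{\bf Proof:} Let $\square_i$ be the Dolbeault Laplacian acting on the
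$(0,1)$-forms on $Y_i(\bC)$ with values in $\cL$. By the Bochner--Kodaira
inequality, its spectrum is bounded below by a number $\lambda>0$ which depends
only on the curvature of $\cL\otimes\omega^{-1}$. This number is thus
independent of $i$. Let $\theta_i(u)$ be the trace of $e^{-u\square_i}$, and let
$\zeta_i$ be the spectral zeta function of $\square_i$.

Let $\chi_i$ be the arithmetic degree of the determinant of the cohomology of
$\cL$ on $\cY_i$, endowed with the Quillen metric. By the definition of this
metric,
\begin{equation}\label{eq.quillen}
\chi_i=-\log\covol\Lambda_i(k)-\log|H^1(\cY_i,\cL)|\pm\tfrac12\zeta_i'(0).
\end{equation}
The sign will play no role, and a different normalization of the $L^2$-norm
changes this formula only by $O(\delta_i)$.

The arithmetic Riemann--Roch theorem of Gillet and Soul\'e (\cite{G-S},
Theorem 7) applies to the regular arithmetic surface $\cY_i$. It states that
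$\chi_i$ is the arithmetic degree of the codimension $2$ part of
$$
\widehat{\rm ch}(\cL)\,\widehat{\rm Td}(\cY_i/\bZ)
-a\big({\rm ch}(\cL_{\bC})\,{\rm Td}(TY_i)\,R(TY_i)\big).
$$
Here $\widehat{\rm Td}(\cY_i/\bZ)$ is the arithmetic Todd class of the relative
tangent complex, and the second term comes from a characteristic class on
$Y_i(\bC)$. The morphism $\cY_i\to\cY_0$ is finite \'etale, and our metrics are
pulled back from $\cY_0$. So the whole expression is the pull-back of the
corresponding one on $\cY_0$. The projection formula gives
$$\chi_i=2^i\chi_0.$$
The term $\log|H^1(\cY_i,\cL)|$ in \eqref{eq.quillen} is nonnegative. It thus
remains to show that $\zeta_i'(0)=O(2^i)$.

Let $H_i$ be the heat kernel of $\square_i$. For $y\in Y_i(\bC)$ above
$y_0\in Y_0(\bC)$, we have
$$H_0(u,y_0,y_0)=\sum_{y'}H_i(u,y,y'),$$
where $y'$ runs through the fiber above $y_0$. Suppose that $0<u\le1$. By Kato's
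inequality \cite{HSU}, $|H_i|$ is at most a constant times the scalar heat
kernel of $Y_i(\bC)$. This constant depends only on the curvatures. The terms
with $y'\ne y$ therefore contribute at most a constant times
$$\sum_{\gamma\ne1}\widetilde H(u,\tilde y,\gamma\tilde y),$$
where $\widetilde H$ is the scalar heat kernel of the universal cover of
$Y_0(\bC)$, $\tilde y$ is a lift of $y$, and $\gamma$ runs through the
topological fundamental group of $Y_0(\bC)$. By the Gaussian bound for
$\widetilde H$ (see \cite{Don}), this sum is $O(e^{-\alpha/u})$ for some
$\alpha>0$, uniformly in $\tilde y$. Integrating over $y$, we find that
$$
\theta_i(u)-2^i\theta_0(u)=O(2^ie^{-\alpha/u})\qquad\mbox{for } 0<u\le1.
$$
In particular $\theta_i(1)=O(2^i)$. The bound on the spectrum then gives
$\theta_i(u)=O(2^ie^{-\lambda u})$ for $u\ge1$. In the identity
$$
\zeta_i(s)-2^i\zeta_0(s)=\frac1{\Gamma(s)}\int_0^\infty
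\big(\theta_i(u)-2^i\theta_0(u)\big)u^{s-1}\,du,
$$
the integral is thus an entire function of $s$, and its value at $s=0$ is
$O(2^i)$. This value equals $\zeta_i'(0)-2^i\zeta_0'(0)$, and the proposition
follows. \qed

\medskip
Let $D:=[L:\bQ]$, and fix a basis $\omega_1,\dots,\omega_D$ of $\cO_L$ over
$\bZ$. We use it to identify $\cO_L$ with $\bZ^D$. For an integer $R\ge1$, we
call $v\in\Lambda_i(k)\otimes\cO_L$ {\it $R$-small} if, for every $P\in\cP_i$,
all the coordinates of $v(P)$ lie in $[-R,R]$. The values on $\cP_i$ of the
$R$-small functions thus belong to a finite subset of $\cO_L$ which does not
depend on $i$.

\begin{prop}\label{pro.count}
There is a constant $c_2$ with the following property. For all $i$ and $R$,
there is a set $\cC\subset\Lambda_i(k)\otimes\cO_L$ with
$$|\cC|\ge R^{Dm_i(k)}e^{-c_2\delta_i}$$
such that the difference of any two elements of $\cC$ is $R$-small.
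\end{prop}

\noindent{\bf Proof:} Choose disjoint coordinate disks around the points of
$Y_0(\bC)$ above $T$, with closures avoiding the poles of $x$. Each of them
lifts to $2^i$ disjoint isometric copies in $Y_i(\bC)$. The mean value
inequality on these disks gives a constant $c$ such that
$$
\sum_{P\in Y_i(\bC),\ x(P)\in T}|v(P)|^2\le c\,\|v\|_{L^2}^2
\qquad\mbox{for all } v\in\Lambda_i(k)\otimes\bR.
$$
View $\Lambda_i(k)\otimes\cO_L=\bigoplus_j\Lambda_i(k)\,\omega_j$ as an
orthogonal sum of $D$ copies of $\Lambda_i(k)$. Applying the inequality at each
embedding of $L$, we see that the evaluation map
$$
\Lambda_i(k)\otimes\cO_L\longrightarrow\cO_L^{\cP_i}=\bZ^{D|\cP_i|}
$$
has operator norm bounded independently of $i$. It is injective, because
$|\cP_i|>(k-1)\delta_i$. By \ref{pro.covol}, its image $W$ is a lattice of rank
$Dm_i(k)$ and of covolume at most $e^{c_2\delta_i}$, for some constant $c_2$.

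Let $\Omega$ be the intersection of $W\otimes\bR$ with the cube
$[-R/2,R/2]^{D|\cP_i|}$. Vaaler's theorem \cite{Vaa} states that every section
of a centered unit cube by a linear subspace has volume at least $1$. So
$\Omega$ has volume at least $R^{Dm_i(k)}$. The average number of points of $W$
in a translate of $\Omega$ is ${\rm vol}(\Omega)/\covol W$. Choose a translate
containing at least this many points, and let $\cC$ be the corresponding set of
functions. \qed

\medskip
Let $U\subset T$ be a subset with $k$ elements. For
$v\in\Lambda_i(k)\otimes\cO_L$, define
$$
\wt_U(v):=|\{P\in\cP_i \ : \ x(P)\in U \mbox{ and } v(P)\ne0\}|.
$$
There are $k\delta_i>\deg\cL$ points above $U$, so $v$ is determined by its
values at these points. The next lemma shows that most integers between $1$ and
$k\delta_i$ occur as the weight of a small function.

\begin{lemma}\label{lem.weights}
Let $k=10h$ and $M_i:=10h\delta_i$. There is an integer $R_0$ such that, for all
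$i$ and all $U\subset T$ with $|U|=k$, at least $\frac45M_i$ of the integers
$1,\dots,M_i$ are of the form $\wt_U(v)$ with $v$ an $R_0$-small element of
$\Lambda_i(k)\otimes\cO_L$.
\end{lemma}

\noindent{\bf Proof:} We use the following inequality of Delsarte \cite{Del}.
Consider a set of words of length $M$ in an alphabet with $n$ letters. Suppose
that the Hamming distances between distinct words of the set take $s$ different
values. Then the set has at most
$$\sum_{j=0}^s\binom Mj(n-1)^j\le 2^Mn^s$$
elements.

Let $\cC$ be as in \ref{pro.count}. At any point of $\cP_i$, the elements of
$\cC$ take at most $(R+1)^D$ values. Their values above $U$ thus form $|\cC|$
distinct words of length $M_i$, which we may write in an alphabet with $(R+1)^D$
letters. The distance between the words attached to $v$ and $v'$ is
$\wt_U(v-v')$, and $v-v'$ is $R$-small. Let $s$ be the number of nonzero
distances. By \eqref{eq.rank} we have $m_i(k)\ge\frac9{10}M_i$. Hence
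$$
R^{9DM_i/10}\,e^{-c_2M_i}\le 2^{M_i}(R+1)^{Ds},
$$
that is,
$$
\frac{s}{M_i}\ge\frac9{10}\cdot\frac{\log R}{\log(R+1)}
-\frac{c_2+\log2}{D\log(R+1)}.
$$
The right hand side does not depend on $i$ or $U$, and it exceeds $\frac45$ for
$R$ large. \qed

\begin{cor}\label{cor.sum}
Let $U_1$ and $U_2$ be subsets of $T$ with $10h$ elements each. Let $e$ be an
integer with $5h\delta_i\le e\le15h\delta_i$. Then there are $R_0$-small
functions $v_1,v_2\in\Lambda_i(10h)\otimes\cO_L$ such that
$$\wt_{U_1}(v_1)+\wt_{U_2}(v_2)=e.$$
\end{cor}

\noindent{\bf Proof:} There are at least $\frac12M_i-1$ ways to write
$e=e_1+e_2$ with $1\le e_1,e_2\le M_i$. By \ref{lem.weights}, at most
$\frac25M_i$ of them involve an integer which is not a weight of the required
kind. Since $M_i>10$, some decomposition remains. \qed

\begin{emp}{\bf The double covers.}\label{emp.double}
\end{emp}

The map $x$ is unramified above $T$. The zero scheme of $\prod_{t\in T}(x-t)$ on
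$\cY_0$ is therefore \'etale over $\bZ$ outside a finite set of primes. Fix a
prime $q>b$ outside this set. Since $\cY_i\to\cY_0$ is \'etale, the
corresponding zero scheme on $\cY_i$ is \'etale at $q$ for every $i$.

Let $U_1,\dots,U_l$ be disjoint subsets of $T$, each with more than $h$
elements. Let $T'$ be the complement of their union in $T$. Set
$w_j:=\prod_{t\in U_j}(x-t)$. Given functions
$v_j\in\Lambda_i(|U_j|)\otimes\cO_L$, we define
\begin{equation}\label{eq.f}
f:=1+q\sum_{j=1}^l\frac{v_j}{w_j}\in L(Y_i),\qquad
e:=\sum_{j=1}^l\wt_{U_j}(v_j).
\end{equation}

\begin{lemma}\label{lem.cover}
Assume that $e>0$.
\begin{enumerate}[\rm a)]
\item The function $f$ has $e$ zeros and $e$ poles, all simple. The poles lie
above $\bigcup U_j$, and the zeros do not.
\item The equation $z^2=f$ defines a curve $Y_f/L$ of genus
$1+(h-1)\delta_i+e$.
\item For each $R$ there is a finite extension $K_R/L$, generated by square
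roots and independent of $i$, such that
$$|Y_f(K_R)|\ge2|T'|\delta_i$$
whenever all the $v_j$ are $R$-small.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof:} The function $v_j/w_j$ vanishes at the poles of $x$. It
has a simple pole at each point $P$ above $U_j$ with $v_j(P)\ne0$, and it has no
other pole. So $f$ has exactly $e$ poles, all simple.

Let $w:=\prod w_j$, and view $w$ and $wf$ as sections of $x^*\cO(\deg w)$ on
$\cY_i\otimes\cO_L$. They are congruent modulo $q$. Let ${\mathfrak q}$ be a
prime of $L$ above $q$. The zero scheme of $wf$ is proper over $\cO_L$. Its
fiber at ${\mathfrak q}$ is the same as that of the zero scheme of $w$, and is
thus \'etale. The support of its sheaf of relative differentials is closed and
misses this fiber, so it misses the generic fiber as well. Hence the divisor of
$wf$ on $Y_{i,L}$ is reduced. The divisor of $f$ is obtained from it by
subtracting the sum of all the points above $\bigcup U_j$. This proves a).

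The double cover $z^2=f$ has $2e>0$ branch points, so it is geometrically
connected. Part b) follows from \eqref{eq.genus} and the Riemann--Hurwitz
formula.

Let $P\in\cP_i$ lie above $t\in T'$. Then $f(P)=1+q\sum v_j(P)/w_j(t)$. The
integers $w_j(t)$ are prime to $q$, so that $f(P)\ne0$. If the $v_j$ are
$R$-small, then $f(P)$ belongs to a finite subset of $L$ which does not depend
on $i$. Let $K_R$ be generated over $L$ by the square roots of the elements of
this subset. Both points of $Y_f$ above $P$ are rational over $K_R$, and c)
follows. \qed

\medskip
We can now prove the result announced in the introduction.

\begin{thm}\label{thm.main}
For every $C>0$ there is a number field $K$ such that $B(g,K)\ge Cg$ for all
$g\ge2$. One may take $K$ to be a Galois extension of $\bQ$ whose degree is a
power of $2$.
\end{thm}

\noindent{\bf Proof:} Choose $h$ satisfying \eqref{eq.large} and such that
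$|T|\ge(6C+20)h$. Choose disjoint subsets $U_1$ and $U_2$ of $T$ with $10h$
elements each. The complement $T'$ of their union has at least $6Ch$ elements.

Let $g>6h\delta_0$. Since $\delta_{i+1}=2\delta_i$, there is an $i$ with
$$6h\delta_i\le g-1<12h\delta_i.$$
The integer $e:=g-1-(h-1)\delta_i$ then lies between $5h\delta_i$ and
$15h\delta_i$. Take $v_1$ and $v_2$ as in \ref{cor.sum}, and define $f$ by
\eqref{eq.f}. By \ref{lem.cover}, the curve $Y_f$ has genus $g$, and
$$
|Y_f(K_{R_0})|\ge12Ch\delta_i\ge Cg.
$$
The field $K_{R_0}$ does not depend on $g$.

For each of the finitely many $g$ with $2\le g\le6h\delta_0$, take any
hyperelliptic curve $y^2=F(x)$ of genus $g$ over $\bQ$. It acquires at least
$Cg$ points after the adjunction of finitely many square roots. Let $K$ be the
Galois closure over $\bQ$ of the field generated by $K_{R_0}$ and all these
square roots. Its degree is a power of $2$, because $L\subset\bQ_S$. \qed

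\section{Some refinements}\label{sec.ref}

The proof of \ref{thm.main} uses only two of the many functions provided by
\ref{pro.count}. By letting a third function vary, we find that the curves with
many points are numerous in every large genus.

\begin{thm}\label{thm.many}
For every $C>1$ there is a number field $K$ with the following property. For all
sufficiently large $g$, there are at least $C^g$ curves of genus $g$ over $K$,
pairwise non-isomorphic over $\Qb$, each having at least $Cg$ points rational
over $K$.
\end{thm}

\noindent{\bf Proof:} Choose $h$ satisfying \eqref{eq.large} and such that
$|T|\ge(8C+22)h$. Choose disjoint subsets $U_1$, $U_2$, and $U_3$ of $T$ with
$10h$, $10h$, and $2h$ elements, so that $|T'|\ge8Ch$. Let $R\ge R_0$. Given a
large $g$, choose $i$ with
$$(8h-1)\delta_i\le g-1<2(8h-1)\delta_i.$$
In particular, $\delta_i\le g\le16h\delta_i$.

Apply \ref{pro.count} with $k=2h$, and subtract one element of $\cC$ from all
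the others. Since $m_i(2h)\ge h\delta_i\ge g/16$, we obtain at least
$R^{g/16}e^{-c_2g}$ functions $v_3$ which are $R$-small. Their weights
$\wt_{U_3}(v_3)$ take at most $2h\delta_i+1\le g$ values. So at least
$R^{g/16}e^{-c_2g}/g$ of them have the same weight $e_3$.

The integer $g-1-(h-1)\delta_i-e_3$ lies between $5h\delta_i$ and
$15h\delta_i$. By \ref{cor.sum}, it equals $\wt_{U_1}(v_1)+\wt_{U_2}(v_2)$ for
some $R$-small functions $v_1$ and $v_2$, which we fix. Each $v_3$ of weight
$e_3$ now defines a function $f$ by \eqref{eq.f}. By \ref{lem.cover}, the curve
$Y_f$ has genus $g$ and at least $16Ch\delta_i\ge Cg$ points over $K_R$.

We claim that the branch locus of $Y_f\to Y_i$ determines $v_3$. Indeed, it
determines the divisor of $f$, by \ref{lem.cover} a). It then determines $f$,
because $f=1$ at the poles of $x$. Finally, the polar parts of $f$ give the
values of $v_3$ above $U_3$.

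By Hurwitz's bound, a curve of genus $g$ has at most $84g$ involutions. The
quotient by one of them can be identified with $Y_i$ in at most $84g$ ways. So
each isomorphism class over $\Qb$ arises from at most $(84g)^2$ functions $v_3$.
The number of classes is therefore at least $R^{g/16}e^{-c_2g}/(84^2g^3)$. We
fix $R$ with $R^{1/16}e^{-c_2}>C$, and we take $K:=K_R$. \qed

\begin{cor}\label{cor.slow}
Let $d(g)\ge1$ be any function tending to infinity with $g$. Then there are, for
all $g\ge2$, a number field $K_g$ of degree at most $d(g)$ and a curve $X_g/K_g$
of genus $g$, such that
$$\lim_{g\to\infty}\frac{|X_g(K_g)|}{g}=\infty.$$
\end{cor}

\noindent{\bf Proof:} For each integer $C\ge1$, let $K(C)$ be a field as in
\ref{thm.main}, and put $K(0):=\bQ$. Let $C(g)$ be the largest integer $C\le g$
with $[K(C):\bQ]\le d(g)$. Then $C(g)\to\infty$. Take $K_g:=K(C(g))$, and let
$X_g$ be a curve of genus $g$ with at least $C(g)g$ points over this field. \qed

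\begin{remark}
Theorem \ref{thm.main} is compatible with a bound of the form $B(g,K)\le c(K)g$.
It shows that $c(K)$ would have to be unbounded as $K$ varies, even if the bound
were required only along a sequence of genera depending on $K$. Our argument
does not improve the slope $8$ over $\bQ$. The field $L$ grows with $h$, and the
points of $X$ above $T$ are in general already irrational. We do not know
whether there is a number field $K$ for which $B(g,K)/g$ is unbounded.
\end{remark}

\end{document}
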